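\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vac}{\varnothing}
\newcommand{\bk}{\bar\kappa}
\newcommand{\hk}{\hat\kappa}
\DeclareMathOperator{\spec}{spec}
\setlist[enumerate]{font=\normalfont}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sett}[thm]{Setting}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

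\begin{document}

\title{Asymptotically free ultraviolet limits for critical point sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the ultraviolet cutoff from two polaron models whose singularity is critical and excludes the usual interior-boundary conditions: the relativistic Nelson model in three dimensions and the non-relativistic point source in four. For every non-zero charge we renormalise the kinetic energy of the particle by a factor of order $\sqrt{\log\Lambda}$. After a unitary dressing and subtraction of the ground state energy, the Hamiltonians converge in the norm resolvent sense. The limit describes a moving particle that remains coupled to the field. It is asymptotically free, and an interior-boundary condition reappears with a logarithmic correction.
\end{abstract}

\maketitle

\section{Introduction}

Consider a particle in $\R^d$ that creates and annihilates bosons at its own position. With an ultraviolet cutoff $\Lambda$ and at total momentum $P$, its Hamiltonian is
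\begin{equation}\label{eq:H}
 H_\Lambda(P)=\kappa\,\Omega(P-P_f)+H_f+\phi(v_\Lambda)
\end{equation}
on the symmetric Fock space $\F=\Gamma(L^2(\R^d))$. Here $H_f=d\Gamma(\omega)$, $P_f=d\Gamma(k)$, $\phi(f)=a(f)+a^*(f)$, $v_\Lambda=v1_{|k|\le\Lambda}$ and $\kappa>0$. We write $E_\Lambda=\inf_P\inf\spec H_\Lambda(P)$.

Interior-boundary conditions describe such a model without cutoff by prescribing the singularity of the wave function where a boson meets the particle. In the framework of Binz and Lampart~\cite{BL} the basic assumption is that $a(v)$ is bounded relative to the free Hamiltonian, which requires $v/(\Omega+\omega)\in L^2$. We study two local interactions for which this fails logarithmically:
\begin{align*}
 \text{(R)}\quad& d=3,\ \gamma=1, &\Omega(p)&=\sqrt{p^2+m^2}-m, &\omega(k)&=\sqrt{k^2+1}, & v&=g(2\pi)^{-3/2}(2\omega)^{-1/2},\\
 \text{(N)}\quad& d=4,\ \gamma=2, &\Omega(p)&=p^2, &\omega(k)&=k^2+1, & v&=g(2\pi)^{-2}.
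\end{align*}
The exponent $\gamma$ is the order of growth of $\Omega$ and $\omega$. Model (R), with $m>0$, is the relativistic Nelson model, also called the spinless one-particle Yukawa model. Model (N) is a point source of mass $1/(2\kappa)$, in the first dimension where no boundary condition can be imposed on the Laplacian at a point. Both are critical, that is, just renormalisable by power counting.

A formal calculation shows what to expect. For large $\kappa$, second order perturbation theory says that the modes in a shell $S$ change the kinetic energy at small $P$ to
\begin{equation*}
 \Big(\kappa-\frac1\kappa\int_S\frac{v(k)^2}{\Omega(k)^2}\,dk\Big)\Omega(P).
\end{equation*}
Every decade of momenta thus lowers $\kappa^2$ by the same amount. A finite value should remain if one starts from
\begin{equation}\label{eq:b}
 \kappa_\Lambda^2\sim b\log\Lambda,\qquad b:=\frac{g^2}{2\pi^2\gamma},
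\end{equation}
and the effective coupling $g/\kappa$ then vanishes at high energy.

Our main result, Theorem~\ref{thm:main}, establishes this without perturbation theory. For every real $g\ne0$ and every sufficiently large renormalised value $\kappa_*$, there are numbers $\kappa_\Lambda$ satisfying~\eqref{eq:b} and unitaries $U_\Lambda$, independent of $P$, such that
\begin{equation*}
 U_\Lambda^*\big(H_\Lambda(P)-E_\Lambda\big)U_\Lambda\longrightarrow H(P)
\end{equation*}
in the norm resolvent sense, uniformly in $P$. No subsequence is taken. The observables of the field converge as well, and in the limit the field is coupled to the particle with the original form factor $v$. The energy-momentum relation is not flat. In (N) the effective mass is exactly $1/(2\kappa_*)$, while the bare mass tends to zero.

For less singular interactions it suffices to subtract a self-energy. This goes back to Nelson~\cite{Ne}, and the two-dimensional version of (R) was treated by Sloan~\cite{Sl}. Interior-boundary conditions~\cite{TT} give a direct description of such Hamiltonians~\cite{LSTT,LS}, including the three-dimensional version of (N)~\cite{La19}. For $\Omega$ and $\omega$ of equal growth, Lampart~\cite{La23} covered all subcritical power laws. The models (R) and (N) lie at the endpoint excluded there.

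At this endpoint, Gross~\cite{Gr73} obtained a limit for (R) with $\kappa=1$ by a compactness argument. Deckert and Pizzo~\cite{DP} showed for small $g$ that the mass shell then becomes flat, up to errors of order $|g|^{1/2}$, however $m$ depends on $\Lambda$. The problem of obtaining a non-trivial limit by sending the bare mass to zero was formulated for the Pauli--Fierz model by Hiroshima and Spohn~\cite{HS}; see Futakuchi~\cite{Fu} for a recent negative result. Wave function renormalisation for several particle-field models is developed in~\cite{FHV}. To our knowledge, no limit with a moving particle has been constructed before for a critical polaron model.

The proof is a renormalisation group argument. Momentum shells are added from the cutoff downwards, as in Wilson's fixed-source model~\cite{Wi} and in~\cite{DP}, which builds on Pizzo's method~\cite{Pi}. Iterating a map on a Banach space of operators is an idea of Bach, Fr\"ohlich and Sigal~\cite{BFS}. The tuning of an asymptotically free coupling follows the pattern of the Gross--Neveu model~\cite{GK,FMRS}. The particular feature of our map is that it acts on the whole resolvent and changes the representation only by unitaries that commute with the modes still to be added. These modes therefore always couple through the same operator $\phi$, and no vertex corrections have to be followed.

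The article is organised as follows. Section~\ref{sect:frame} introduces the spaces of resolvents. In Section~\ref{sect:map} we construct the renormalisation map and determine the flow of $\kappa$, using a fourth order estimate from Appendix~\ref{app}. The cutoff is removed in Section~\ref{sect:limit}. Section~\ref{sect:appl} treats the mass shell, the behaviour at large momentum and the boundary condition.

\section{Framework}\label{sect:frame}

In this section we define norms in which the interaction with a single shell is a small perturbation of the free resolvent.

\begin{nota}
The vacuum is denoted by $\vac$ and its projection by $\pi_0$. A norm without subscript is the Fock norm or the corresponding operator norm. In (N) we put $m=0$. Throughout,
\[
 \sigma:=\tfrac7{16},\qquad\text{so that}\qquad 1-2\sigma=\tfrac18,\quad 2\sigma-\tfrac12=\tfrac38 .
\]
We write $C_0$ for numerical constants, and $C$ for constants that may depend on the ratio $Q$ introduced next.
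\end{nota}

\begin{sett}
We are given numbers $\rho_0\ge1$ and $Q\ge4$, and a reference value $\bk\ge1$. For $j\ge0$ we use:
\begin{enumerate}[(i)]
 \item the energies $\rho_j=Q^j\rho_0$ and the momenta $r_j=(\rho_j/\bk)^{1/\gamma}$;
 \item the shells $S_j=\{\rho_j\le\omega<\rho_{j+1}\}$, with normalised Lebesgue measure $\mu_j$;
 \item the spaces $\F_j=\Gamma(L^2(\{\omega\ge\rho_j\}))=\F_{j+1}\otimes\Gamma(L^2(S_j))$;
 \item the interactions $\phi_j=\phi(v_\Lambda1_{S_j})$, extended linearly to complex $g$;
 \item the small parameter $\eta=|g|\bk^{-3/8}$.
\end{enumerate}
Operators on a tensor factor are extended by the identity on the other factors.
\end{sett}

The volume $|S_j|$ is comparable to $\rho_{j+1}^{d/\gamma}$. Hence
\begin{equation}\label{eq:avg}
 \sup_p\int|p-k|^{-t}\,d\mu_j(k)\le C_0\,\rho_{j+1}^{-t/\gamma},\qquad 0\le t\le d-1 .
\end{equation}

In (R) the function $\Omega$ looks like $|p|$ on the scales of interest. Its conical singularity is averaged out whenever a boson is present, but not on the vacuum. We therefore treat its value on the vacuum as an independent variable.

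\begin{defn}
In (N) let $Y=\R^4$, $y=P$, $\Omega_y=\Omega(P-P_f)$ and $\partial_*=\frac12\partial_{P_1}^2$. In (R) let
\[
 Y=\{y=(P,z):|z-\Omega(P)|<m/4\},\qquad \Omega_y=z\pi_0+\Omega(P-P_f)(1-\pi_0),\qquad\partial_*=\partial_z ,
\]
and identify $P\in\R^3$ with the point $(P,\Omega(P))\in Y$. On each of our Fock spaces, the \emph{free resolvent} and the \emph{weight} are
\[
 F_\kappa(\zeta,y)=(\kappa\Omega_y+H_f+\zeta)^{-1},\qquad D(\zeta,P)=\bk|P-P_f|^\gamma+H_f+\zeta .
\]
\end{defn}

The averaging is expressed by $L^q$-norms on Fock space.

\begin{defn}
Let $\Psi\in\F_j$ have finitely many components, all bounded and compactly supported. Regard it as a sequence of functions $\Psi^{(n)}\colon S_j^n\to\F_{j+1}$. Starting from $\|\vac\|_q=1$, define recursively
\[
 \|\Psi\|_q^2=\sum_{n\ge0}|S_j|^n\Big(\int\|\Psi^{(n)}\|_q^q\,d\mu_j^{\otimes n}\Big)^{2/q},
\]
and denote the completion by $\F_j^q$. The \emph{strong} and \emph{weak} norms of an operator are
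\[
 \|A\|_s=\max_{q\in\{4/3,2,4\}}\|A\|_{\F^q_j\to\F^q_j},\qquad \|A\|_w=\|A\|_{\F_j^4\to\F_j^{4/3}} .
\]
For a multi-index $\alpha$ we let $\|\cdot\|_{[\alpha]}$ be the strong norm if $|\alpha|\le\gamma$, and the weak norm if $|\alpha|=\gamma+1$.
\end{defn}

The norms $\|\cdot\|_q$ increase with $q$, the case $q=2$ is the Fock norm, and conjugate exponents give dual norms. Thus $\|A\|_w\le\|A\|_s$ and $\|ABA'\|_w\le\|A\|_s\|B\|_w\|A'\|_s$. The strong norm of a multiplication operator is at most its supremum.

\begin{defn}
For $i\ge j$, let $\A_{i,j}$ be the Banach space of functions $A(\zeta,y)$ of $\zeta\ge\rho_j$ and $y\in Y$, with values in the operators on $\F_i$, such that $\partial_y^\alpha A$ exists and is continuous in $\|\cdot\|_{[\alpha]}$ for $|\alpha|\le\gamma+1$, and
\[
 \|A\|_j:=\rho_j^{1-2\sigma}\sup_{\zeta,y}\sum_{|\alpha|\le\gamma+1}r_j^{|\alpha|}\,\|D^\sigma(\partial_y^\alpha A)D^\sigma\|_{[\alpha]}<\infty .
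\]
Let $\B_j$ be the closed subspace of those $W\in\A_{j,j}$ that are covariant under the joint action of $O(d)$ on $P$ and $\F_j$, and satisfy
\begin{equation}\label{eq:norm}
 W(\rho_j,0)\pi_0=\pi_0W(\rho_j,0)=0,\qquad \pi_0\,\partial_y^\alpha W(\rho_j,0)\,\pi_0=0\quad(|\alpha|\le\gamma).
\end{equation}
The \emph{lift} $\iota A$ of $A\in\A_{j+1,j}$ acts on $\Psi^{(0)}$ by $A(\zeta,y)$. For $n\ge1$ it acts on $\Psi^{(n)}(k_1,\dots,k_n)$ by $A(\zeta+\sum\omega(k_i),P-\sum k_i)$.
\end{defn}

These spaces do not depend on $\bk$. If $\bk$ changes by a factor close to one, so do their norms. The next proposition contains the estimates on which the construction rests.

\begin{prop}\label{prop:rules}
Let $i\ge j$ and $\zeta\ge\rho_j$.
\begin{enumerate}[(i)]
 \item For $A,B\in\A_{i,j}$ we have $\|AB\|_j\le C_0\rho_j^{-1}\|A\|_j\|B\|_j$.
 \item Let $\bk m\le\rho_j$ and let $\kappa$ be complex with $|\kappa-\bk|<\bk/2$. Then, on $\F_i$,
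 \[
  r_j^{|\alpha|}\|D\,\partial_y^\alpha F_\kappa\|_{[\alpha]}\le C_0\qquad(|\alpha|\le\gamma+1).
 \]
 In particular $\kappa\mapsto F_\kappa\in\A_{i,j}$ is holomorphic and bounded by $C_0$.
 \item The lift maps $\A_{j+1,j}$ to $\A_{j,j}$ with norm at most $C_0$, and $\iota F_\kappa=F_\kappa$.
 \item On $\F_j$ we have $\|D^{-\sigma}\phi_jD^{-\sigma}\|_s\le C\eta\rho_j^{1-2\sigma}$. Hence $\|A\phi_jB\|_j\le C\eta\|A\|_j\|B\|_j$.
 \item Let $D_*=D(\rho_j,0)/\rho_j$ and $\|B\|_*=\|D_*^\sigma BD_*^\sigma\|_s$. Then $\|D^{\pm\sigma}BD^{\mp\sigma}\|_s\le C_0\|B\|_*$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) This follows from the Leibniz rule and $D\ge\rho_j$. In each term at most one factor needs the weak norm.

(ii) Since $\Omega(p)\ge|p|^\gamma-m$, the real part of $\kappa\Omega_y+H_f+\zeta$ is at least $D/8$. For $1\le|\alpha|\le\gamma$ we have $r_j^{|\alpha|}|\kappa\partial^\alpha\Omega_y|\le C_0D$. The derivatives of order $\gamma+1$ vanish in (N). In (R) they are bounded pointwise by $C_0|P-P_f|^{-1}(1-\pi_0)$. Split this multiplication operator according to the highest occupied shell $S_l$. In the innermost integral, which is over $S_l^n$, apply H\"older's inequality with $\frac34=\frac14+\frac12$ and use~\eqref{eq:avg} with $t=2$. This bounds the weak norm by $C_0\sum_{l\ge i}\rho_{l+1}^{-1}\le C_0/r_j$. The claim follows by differentiating $F_\kappa$.

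(iii) The weight on $\F_j$ is the lift of the weight on $\F_{j+1}$, and fibrewise bounds in the strong or weak norm carry over to $\F_j$. The chain rule produces bounded factors, except for the term $\partial^2\Omega(P-\sum k_i)\,\partial_zA$ in (R). Here $n\ge1$, and H\"older's inequality on $S_j^n$ gives the required factor $C_0/r_j$ as in (ii). Continuity in norm is preserved because the arguments stay in a compact set for each $n$, while the unweighted norms are $O(n^{-2\sigma})$.

(iv) Let $f=v_\Lambda1_{S_j}$, so that $|S_j|^{1/2}\|f\|_\infty\le C|g|\rho_j$. Consider $a^*(f)$ from the sector with $n-1$ bosons in $S_j$ to the sector with $n$. It is $n^{-1/2}$ times a sum of $n$ terms of equal norm. On the first sector $D^{-\sigma}\le(n\rho_j)^{-\sigma}$, and on the second
\[
 D^{-\sigma}\le(n\rho_j)^{3/8-\sigma}\big(\bk|P-P_f|^\gamma\big)^{-3/8}.
\]
Bound the $L^q(\mu_j)$-norm in the momentum of the new boson by the $L^4(\mu_j)$-norm. By Minkowski's inequality the latter may be moved inside the norm of $\F^q_{j+1}$, whose exponents are all at most $4$. With~\eqref{eq:avg} for $t=3\gamma/2$ we obtain the bound
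\[
 C\sqrt n\,|g|\rho_j\,(n\rho_j)^{-1/2}(\bk\rho_j)^{-3/8}=C\eta\rho_j^{1/8},
\]
uniformly in $n$. The annihilation operator is estimated by duality. The second claim follows as in (i). The product is differentiable because, as $\sigma>1/4$, its truncations in $n$ converge uniformly in the unweighted norms, together with their derivatives.

(v) The number $\tau=\bk|P|^\gamma+\zeta$ satisfies
\begin{equation}\label{eq:peetre}
 D\le2\tau D_*,\qquad \tau\le2DD_* .
\end{equation}
Thus $(D/\tau)^{\pm\sigma}D_*^{-\sigma}$ is bounded, which proves the claim.
\end{proof}

\section{The Renormalisation Map}\label{sect:map}

We describe the particle coupled to the modes with $\omega\ge\rho_j$ by a pair $(\kappa,W)$ with $W\in\B_j$. The pair stands for the resolvent $F_\kappa+W$. In this section we construct the map from level $j+1$ to level $j$ and study its trajectories.

\subsection{A single step}

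Assume $\bk m\le\rho_j$ and $|\kappa-\bk|<\bk/4$. For $W\in\B_{j+1}$ and $\zeta\ge\rho_j$ put
\[
 \zeta^+=\max\{\zeta,\rho_{j+1}\},\quad t=\zeta^+-\zeta,\quad W^+(\zeta,y)=W(\zeta^+,y),\quad T=1+tF_\kappa(\zeta,y).
\]
Then $\|W^+\|_j\le\|W\|_{j+1}$. The linear part of our map will be
\[
 \cL_\kappa W:=\iota(TW^+T).
\]
The conditions~\eqref{eq:norm} make it a contraction.

\begin{lem}\label{lem:contr}
The operator $\cL_\kappa$ maps $\B_{j+1}$ to $\B_j$ with norm at most $C_0Q^{-1/16}$.
\end{lem}

\begin{proof}
Covariance and~\eqref{eq:norm} are preserved, since $T$ is covariant and commutes with $\pi_0$. By Proposition~\ref{prop:rules}(iii) it is enough to estimate $\|TW^+T\|_j$ for $\|W\|_{j+1}=1$. If $\zeta\ge\rho_{j+1}$, then $T=1$ and the prefactor in the norm gains $Q^{-1/8}$. Now let $\zeta<\rho_{j+1}$, $D^+=D(\rho_{j+1},P)$ and
\[
 s=\min\{1,(\bk|P|^\gamma+\zeta)/\rho_{j+1}\}\in[1/Q,1].
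\]
We decompose all operators into blocks with respect to $\pi_0$. The quantity
\[
 \rho_{j+1}^{1-2\sigma}\,r_j^{|\alpha|}\,\|(D^+)^\sigma(\partial^\alpha W^+)(D^+)^\sigma\|_{[\alpha]}
\]
is at most $1$ for every block. We claim that it is at most $C_0s^{1/\gamma}$ for the off-diagonal blocks, and at most $C_0s^{1+1/\gamma}$ for the vacuum block. Only $s<1$ needs an argument. In that case $|P|$, $m$ and $r_j$ are at most $s^{1/\gamma}r_{j+1}$. So $y$ is joined to $0$ by a path in $Y$ of length at most $C_0s^{1/\gamma}r_{j+1}$, along which $D^+$ changes by bounded factors. The claim follows from~\eqref{eq:norm} by integrating derivatives along such paths.

Next consider the outer factors $r_j^{|\alpha|}(D/D^+)^\sigma\partial^\alpha T$. On $\vac^\perp\subset\F_{j+1}$ we have $D\ge\rho_{j+1}\ge t$, so by Proposition~\ref{prop:rules}(ii) their norm $\|\cdot\|_{[\alpha]}$ is at most $C_0$. On $\vac$ we have $t/D\le1/s$ and $D/D^+\le s$, so they are at most $C_0s^{\sigma-1}$. As $1/\gamma\ge1/2$, the Leibniz rule gives the bound
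\[
 C_0Q^{-1/8}\big(1+s^{\sigma-1/2}+s^{2\sigma-1/2}\big)\le C_0Q^{-1/16}.\qedhere
\]
\end{proof}

We now fix $Q$ so large that $\|\cL_\kappa\|\le1/16$ and $(2/Q)^\sigma\le1/4$.

\begin{constr}\label{constr}
Let $W\in\B_{j+1}$, and let $\|W\|_{j+1}$ and $\eta$ be small. We define $(\kappa',W')$ in four steps.

\emph{Step 1.} Extend the resolvent to $\zeta\ge\rho_j$ by
\[
 \widehat R=F_\kappa+\sum_{n\ge0}(tTW^+)^n\,TW^+T .
\]
Since $T^{-1}=1-tF_\kappa(\zeta^+,y)$, this equals $R^+(1-tR^+)^{-1}$ for $R^+=(F_\kappa+W)(\zeta^+,y)$.

\emph{Step 2.} Add the shell $S_j$:
\[
 X=\sum_{n\ge0}\iota\widehat R\,\big(-\phi_j\,\iota\widehat R\big)^n .
\]

\emph{Step 3.} Let $\pi$ be the Riesz projection of $\rho_jX(\rho_j,0)$ for the circle of radius $1/4$ around $1$. It has rank one, and we write the corresponding eigenvalue of $X(\rho_j,0)$ as $(\rho_j+E)^{-1}$. Set
\[
 u=\big(1+(\pi-\pi_0)(2\pi_0-1)\big)\big(1-(\pi-\pi_0)^2\big)^{-1/2},\qquad R'=u^{-1}X(1-EX)^{-1}u .
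\]
Then $u\pi_0u^{-1}=\pi$, and $u$ is unitary if $\pi$ is orthogonal~\cite[I.4.6, I.6.8]{Ka}.

\emph{Step 4.} Extract the new coefficient:
\[
 \kappa'=-\rho_j^2\,\partial_*\langle\vac,R'(\rho_j,y)\vac\rangle\big|_{y=0},\qquad W'=R'-F_{\kappa'} .
\]
\end{constr}

None of these formulas involves the reference value $\bk$.

\begin{prop}\label{prop:step}
There is a numerical constant $\varepsilon_0>0$ such that $\kappa'$, $W'\in\B_j$, $E$ and $u$ are holomorphic functions of $(\kappa,W,g)$ on the set where $|\kappa-\bk|<\bk/4$, $\|W\|_{j+1}<\varepsilon_0$ and $\eta<\varepsilon_0$. There they satisfy
\begin{equation}\label{eq:step}
 \|W'-\cL_\kappa W\|_j+\frac{|\kappa'-\kappa|}{\bk}\le C\big(\eta+\|W\|_{j+1}^2\big),\qquad \frac{|E|}{\rho_j}+\|u^{\pm1}-1\|_*\le C\eta .
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:rules} the series in Steps 1 and 2 converge, and $\|X-F_\kappa\|_j\le C\varepsilon_0$. The multiplication operator $\rho_jF_\kappa(\rho_j,0)$ equals $1$ on $\vac$ and has modulus at most $1/2$ on $\vac^\perp$. Expanding the contour integral in a Neumann series gives $\|\pi-\pi_0\|_*\le C\varepsilon_0$. The norm $\|\cdot\|_*$ is submultiplicative, so $\|u^{\pm1}-1\|_*$ and $|E|/\rho_j$ are at most $C\varepsilon_0$. Parts (i) and (v) of Proposition~\ref{prop:rules} then give $\|R'-F_\kappa\|_j\le C\varepsilon_0$. Step 4 applied to $F_\kappa$ returns $\kappa$, and $\rho_jr_j^{-\gamma}=\bk$. Hence $|\kappa'-\kappa|/\bk$ and $\|W'\|_j$ are at most $C\varepsilon_0$. All these operations are holomorphic and respect covariance.

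By Step 3, $R'(\rho_j,0)$ commutes with $\pi_0$ and equals $1/\rho_j$ on $\vac$. This is the first condition in~\eqref{eq:norm}. Covariance reduces the second one to the condition for $\partial_*$, which holds by Step 4. Thus $W'\in\B_j$.

For $g=0$, the operator $X(\rho_j,0)$ already commutes with $\pi_0$ and equals $1/\rho_j$ on $\vac$. So $u=1$, $E=0$ and $R'=F_\kappa+\cL_\kappa W+O(\|W\|_{j+1}^2)$. As $\cL_\kappa W\in\B_j$, this proves~\eqref{eq:step} for $g=0$. The general case follows from the Schwarz lemma in the variable $g$.
\end{proof}

\subsection{Trajectories}

From now on $g\ne0$ is real and fixed, and constants may depend on it. We let $\kappa_{\min}$ be a large number depending only on $g$.

\begin{defn}
The \emph{trajectory} with top level $J$ and bare value $\kappa>0$ starts from $(\kappa_J,W_J)=(\kappa,0)$. Construction~\ref{constr} leads from $(\kappa_{j+1},W_{j+1})$ to $(\kappa_j,W_j)$ as long as $\kappa_{j+1}\ge\kappa_{\min}$ and $\kappa_{j+1}m\le\rho_j$. With $u_j$ and $E$ taken from this step we put
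\[
 U_J=1,\quad U_j=U_{j+1}u_j,\qquad E_J=0,\quad E_j=E_{j+1}+E .
\]
Along a trajectory, $\|\cdot\|_j$ is taken with $\bk=\kappa_j$, and $\eta_j=|g|\kappa_j^{-3/8}$.
\end{defn}

We also need the true coefficient of the mass shell. For a pair $(\kappa,W)$ at level $j$ we set $\hk=\kappa$ in (R), and in (N)
\[
 \hk=\kappa-\rho_j^2\big\langle\vac,(\partial_{P_1}W)\,(\rho_j^{-1}-F_\kappa-W)^{-1}\,(\partial_{P_1}W)\vac\big\rangle .
\]
Here everything is evaluated at $(\rho_j,0)$ and the inverse is taken on $\vac^\perp$. For small $W$ this is a holomorphic function with
\begin{equation}\label{eq:hk}
 |\hk-\kappa|\le C\bk\|W\|_j^2 .
\end{equation}

\begin{lem}\label{lem:traj}
Along a trajectory, $\kappa_j$ and $E_j$ are real, $U_j$ is unitary, and
\begin{equation}\label{eq:apriori}
 \|W_j\|_j+|\kappa_j/\kappa_{j+1}-1|\le C\eta_j .
\end{equation}
The operator $H_j(y)=\kappa\Omega_y+H_f+\sum_{i=j}^{J-1}\phi_i$ on $\F_j$ satisfies
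\begin{equation}\label{eq:meaning}
 U_j^*\big(H_j(y)-E_j+\zeta\big)^{-1}U_j=(F_{\kappa_j}+W_j)(\zeta,y),\qquad\zeta\ge\rho_j .
\end{equation}
For small $y$ the bottom of its spectrum is a simple eigenvalue $e_j(y)$, with $e_j(0)=E_j$ and $\partial_*e_j(0)=\hk_j$.
\end{lem}

\begin{proof}
We argue by downward induction. Allowing a factor $2$ for the change of reference value,~\eqref{eq:step} gives
\[
 \|W_j\|_j\le\tfrac18\|W_{j+1}\|_{j+1}+C\big(\eta_{j+1}+\|W_{j+1}\|_{j+1}^2\big).
\]
Together with the bound on $\kappa'-\kappa$, this propagates~\eqref{eq:apriori} if $\kappa_{\min}$ is large.

Assume~\eqref{eq:meaning} at level $j+1$. Step 1 is the resolvent identity and extends it to $\zeta\ge\rho_j$. Decomposing with respect to the bosons in $S_j$, we find
\[
 \iota\widehat R=U_{j+1}^*\big(H_j(y)-\phi_j-E_{j+1}+\zeta\big)^{-1}U_{j+1}.
\]
The operator $\phi_j$ is infinitesimally bounded relative to $H_j(y)-\phi_j$ and commutes with $U_{j+1}$. Step 2 gives $X(1+\phi_j\iota\widehat R)=\iota\widehat R$. So $X$ is a bounded left inverse of the self-adjoint operator $U_{j+1}^*(H_j(y)-E_{j+1}+\zeta)U_{j+1}$, and hence its inverse. This holds for all $\zeta\ge\rho_j$, so $X$ is positive. Step 3 selects the largest eigenvalue of $X(\rho_j,0)$, and its projection is orthogonal. This proves~\eqref{eq:meaning}, the identity $e_j(0)=E_j$, and the statements on reality and unitarity.

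Finally, the largest eigenvalue of~\eqref{eq:meaning} at $\zeta=\rho_j$ is $(e_j(y)-E_j+\rho_j)^{-1}$. Perturbation theory in $y$, to first order in (R) and to second order in (N), gives $\partial_*e_j(0)=\hk_j$.
\end{proof}

Two trajectories that have the same coefficient at a low level are close at all levels far from their tops.

\begin{lem}\label{lem:compare}
Let $(\kappa_j,W_j)$ and $(\tilde\kappa_j,\widetilde W_j)$ be trajectories, both defined for $i\le j\le n$, with the same interactions $\phi_i,\dots,\phi_{n-1}$ and the same value of $\hk_i$. Then
\[
 |\log(\kappa_j/\tilde\kappa_j)|\le\|W_j-\widetilde W_j\|_j\le2^{j-n}\qquad(i\le j\le n).
\]
\end{lem}

\begin{proof}
Let $\xi_j=|\log(\kappa_j/\tilde\kappa_j)|$ and $\delta_j=\|W_j-\widetilde W_j\|_j$. Suppose that $\xi_{j+1}\le1/10$. Apply Cauchy's estimate to~\eqref{eq:step}, on discs of radius $\sqrt{\eta_{j+1}}$ in the variables $(\kappa/\bk,W)$ around the segment joining the two pairs. Apply it also to $\kappa\mapsto\cL_\kappa$. This gives
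\begin{equation}\label{eq:cone}
 \delta_j\le\tfrac14\delta_{j+1}+\varepsilon\xi_{j+1},\qquad |\xi_j-\xi_{j+1}|\le\varepsilon(\xi_{j+1}+\delta_{j+1}),
\end{equation}
with $\varepsilon=C\sqrt{\eta_{j+1}}\le1/10$. In the same way,~\eqref{eq:hk} and the hypothesis imply $\xi_i\le(\xi_i+\delta_i)/10$, so $\xi_i\le\min\{\delta_i,C\eta_i\}$.

Assume that $\xi_j\le\delta_j\le C\eta_j$ for some $j<n$. Then $\xi_{j+1}\le1/10$ by~\eqref{eq:apriori}, so~\eqref{eq:cone} holds. If $\xi_{j+1}>\delta_{j+1}$, it would give
\[
 \xi_j\ge(1-2\varepsilon)\xi_{j+1}>(\tfrac14+\varepsilon)\xi_{j+1}\ge\delta_j,
\]
a contradiction. Hence $\xi_{j+1}\le\delta_{j+1}$, and $\delta_{j+1}\le C\eta_{j+1}$ by~\eqref{eq:apriori}. By induction this holds on all levels. Now~\eqref{eq:cone} yields $\delta_j\le\delta_{j+1}/2$, and $\delta_n\le1$.
\end{proof}

\subsection{Asymptotic freedom}

The bound~\eqref{eq:apriori} is too rough to determine the flow of $\kappa_j$. However, Lemma~\ref{lem:compare} reduces this problem to a short trajectory, for which the perturbation series converges.

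\begin{lem}\label{lem:beta}
Along a trajectory, for $j\ge1$ and $2\kappa_{j+1}m\le\rho_j$,
\[
 \hk_{j+1}^2-\hk_j^2=2\int_{S_j}\frac{v_\Lambda(k)^2}{\Omega(k)^2}\,dk+O\big(\kappa_j^{-1/5}\big),
\]
uniformly in $j$, $J$, $\Lambda$, $\rho_0$ and $m$, for sufficiently large $\kappa_j$.
\end{lem}

\begin{proof}
Let $w=\lceil3\log_2\kappa_j\rceil+1$, and suppose first that $J-j\le w$. By~\eqref{eq:apriori} and~\eqref{eq:hk}, both $\hk_j$ and $\hk_{j+1}$ equal $\kappa(1+O(w\kappa^{-3/8}))$, where $\kappa$ is the bare value.

Replace $g$ by a complex variable $g'$ with $|g'|<c\kappa^{3/8}/w$, where $c$ is small. Proposition~\ref{prop:step} can then be iterated $J-j$ times with the fixed reference value $\bk=\kappa$. Indeed, the norms of the $W_i$ stay below $Cc/w$ and the total change of the coefficient stays below $Cc\kappa$. So $\hk_j$ and $\hk_{j+1}$ are holomorphic in this disc and bounded by $2\kappa$. By Lemma~\ref{lem:traj} their Taylor coefficients are those of Rayleigh--Schr\"odinger perturbation theory, and the odd ones vanish. At $g'=g$, Cauchy's estimate bounds the terms of order six and higher by
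\[
 C\kappa\,(w\kappa^{-3/8})^6=Cw^6\kappa^{-5/4}.
\]
Orders two and four are given in Lemma~\ref{lem:pert}. We obtain
\[
 \hk_{j+1}-\hk_j=\frac1\kappa\int_{S_j}\frac{v_\Lambda^2}{\Omega^2}\,dk+O(w^6\kappa^{-5/4}).
\]
The integral is bounded, so multiplication by $\hk_{j+1}+\hk_j$ proves the claim.

If $J-j>w$, consider the trajectories with top level $j+w$ and bare values between $\frac9{10}\hk_j$ and $\frac{11}{10}\hk_j$. They reach level $j$, with a relative change $O(w\kappa_j^{-3/8})$ of the coefficient. By continuity one of them has the same value $\hk_j$ as the given trajectory. By Lemma~\ref{lem:compare} and Cauchy's estimate for $\hk$, the two values of $\hk_{j+1}$ differ by at most $C\kappa_j2^{1-w}\le C\kappa_j^{-2}$. The claim thus follows from the first case.
\end{proof}

We can now choose the bare value. For large $\Lambda$, let $J$ be the least integer with $\rho_J>\sup_{|k|\le\Lambda}\omega(k)$. Then $v_\Lambda=v$ on $S_j$ for $j\le J-2$.

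\begin{prop}\label{prop:tune}
Let $\kappa_*$ be sufficiently large, depending only on $g$, and put $\rho_0=\max\{1,8\kappa_*m\}$. For every large $\Lambda$ there is a bare value $\kappa_\Lambda$ whose trajectory reaches level $0$ with
\begin{equation}\label{eq:rencond}
 \hk_0=\kappa_* .
\end{equation}
Along these trajectories $\kappa_j^2/\log\rho_j\to b/\gamma$ as $j\to\infty$, uniformly in $\Lambda$ subject to $J\ge j$.
\end{prop}

\begin{proof}
Let $I_J=[\kappa_*/4,2^J\kappa_*]$, $I_j=[\kappa_*/2,2^j\kappa_*]$ for $0<j<J$, and $I_0=\{\kappa_*\}$. We construct nested compact intervals of bare values, the $j$-th of which is mapped onto $I_j$ by $\hk_j$. For $j=J$ take $I_J$ itself.

Suppose this has been done at level $j+1$. On that interval $\kappa_*/8\le\kappa_{j+1}\le2^{j+2}\kappa_*$, so $2\kappa_{j+1}m\le\rho_j$ and the next step can be taken. The function $\hk_j$ is continuous and $\hk_j/\hk_{j+1}\in[1/2,2]$. For $0<j<J-1$ the integral in Lemma~\ref{lem:beta} has a positive lower bound, so for large $\kappa_*$
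\begin{equation}\label{eq:mono}
 \hk_{j+1}^2-\hk_j^2\ge c>0 .
\end{equation}
In all cases the range of $\hk_j$ contains $I_j$, and a suitable subinterval is mapped onto $I_j$. At level $0$ this gives~\eqref{eq:rencond}.

By~\eqref{eq:mono}, $\kappa_j\to\infty$ uniformly in $\Lambda$, so the errors in Lemma~\ref{lem:beta} tend to zero. The last claim follows by summing over the levels, since $2\int_{1\le|k|\le K}v^2/\Omega^2\sim b\log K$ in both models.
\end{proof}

\section{Removal of the Cutoff}\label{sect:limit}

In this section we pass to the limit. For given $j$ we write $\F=\F_j\otimes\F^<$, where $\F^<$ is the Fock space of the modes with $\omega<\rho_j$. We denote by $H_f^<$ and $P_f^<$ the energy and momentum of these modes, and put $\phi^<=\phi(v1_{\omega<\rho_j})$. Constants may now also depend on $m$ and $\kappa_*$.

\begin{thm}\label{thm:main}
Consider model \textup{(R)} with any $m>0$, or model \textup{(N)}, and let $g\in\R\setminus\{0\}$. Let $\kappa_*$ be sufficiently large, depending only on $g$, and take $\kappa=\kappa_\Lambda$ from Proposition~\ref{prop:tune} in~\eqref{eq:H}. Then there are unitaries $U_\Lambda$, $V_j$ and self-adjoint operators $H(P)\ge0$ on $\F$ with the following properties.
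\begin{enumerate}[(i)]
 \item $\kappa_\Lambda^2/\log\Lambda\to g^2/(2\pi^2\gamma)$ as $\Lambda\to\infty$.
 \item The Hamiltonians converge:
 \[
  \lim_{\Lambda\to\infty}\sup_{P}\big\|U_\Lambda^*(H_\Lambda(P)-E_\Lambda+1)^{-1}U_\Lambda-(H(P)+1)^{-1}\big\|=0 .
 \]
 \item For every $j$ and every bounded operator $B$ on $\F^<$ we have $U_\Lambda^*BU_\Lambda\to V_j^*BV_j$ in norm. Moreover, there are self-adjoint operators $h_j(P)$ on $\F_j$ such that
 \[
  V_jH(P)V_j^*=h_j(P-P_f^<)+H_f^<+\phi^< .
 \]
 \item The coefficients $\kappa_j$ converge as $\Lambda\to\infty$. Denoting the limits again by $\kappa_j$ and taking $\bk=\kappa_j$, we have for all large $j$, all $\zeta\ge\rho_j$ and all $P$
 \begin{equation}\label{eq:free}
  \big\|D^\sigma\big(V_j(H(P)+\zeta)^{-1}V_j^*-F_{\kappa_j}(\zeta,P)\big)D^\sigma\big\|\le C\eta_j\,\rho_j^{2\sigma-1},
 \end{equation}
 where $\eta_j=|g|\kappa_j^{-3/8}\to0$.
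\end{enumerate}
\end{thm}

\begin{proof}
Part (i) is the case $j=J$ of Proposition~\ref{prop:tune}. We take $U_\Lambda=U_0$. Then $U_\Lambda=U_jV_j^\Lambda$ with $V_j^\Lambda=u_{j-1}\cdots u_0$.

\emph{Convergence.} For $\Lambda<\Lambda'$ the two trajectories have the same $\hk_0$, and the same interactions below level $J(\Lambda)-1$. By Lemma~\ref{lem:compare}, $(\kappa_j,W_j)$ converges for each $j$ as $\Lambda\to\infty$. By Proposition~\ref{prop:step} so do $u_j$ and $E_j-E_{j+1}$. Hence $V_j^\Lambda$ converges in norm to a unitary $V_j$. This proves the first claim of (iii), since $U_j$ commutes with $B$.

Let $h_j^\Lambda(P)=U_j^*(H_j(P)-E_j)U_j$. By~\eqref{eq:meaning} it is bounded below by $-\rho_j$. For large $\Lambda$,
\begin{equation}\label{eq:split}
 U_j^*(H_\Lambda(P)-E_j)U_j=h^\Lambda_j(P-P_f^<)+H_f^<+\phi^< .
\end{equation}
Without $\phi^<$, the resolvent of the right hand side is
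\[
 R_\Lambda=(F_{\kappa_j}+W_j)(\zeta+H_f^<,P-P_f^<).
\]
It converges in norm to an operator $R$, uniformly in $P$. For large $\zeta$ we have $\|\phi^<R_\Lambda\|\le1/2$, uniformly in $\Lambda$ and $P$, and therefore also $\|\phi^<R\|\le1/2$. The resolvent of~\eqref{eq:split} is $X_\Lambda=R_\Lambda(1+\phi^<R_\Lambda)^{-1}$. With $X$ defined by the same formula from $R$,
\[
 X_\Lambda-X=\big(1+(\phi^<R_\Lambda)^*\big)^{-1}(R_\Lambda-R)(1+\phi^<R)^{-1}\to0 .
\]
Take $j=0$. Then~\eqref{eq:split} and the trial vector $\vac$ show that $-C\le E_\Lambda-E_0\le0$. This difference converges, because $\sup_P\|X_\Lambda\|=(E_\Lambda-E_0+\zeta)^{-1}$. By the resolvent identity the norm limit
\[
 \mathcal R(\zeta,P)=\lim_{\Lambda\to\infty}U_\Lambda^*(H_\Lambda(P)-E_\Lambda+\zeta)^{-1}U_\Lambda
\]
exists for all $\zeta>0$, uniformly in $P$. It is a self-adjoint pseudo-resolvent with $0\le\mathcal R\le1/\zeta$.

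\emph{The estimate~\eqref{eq:free}.} Let $\zeta\ge\rho_j$, $\bk=\kappa_j$ and $\Xi=\phi^<+E_j-E_\Lambda$. We apply Proposition~\ref{prop:rules}(iv) to each shell $S_i$ with $i<j$, fibrewise with respect to the modes below $S_i$. The interaction with the modes $\omega<\rho_0$ is form bounded by $(H_f+1)^{1/2}$. By~\eqref{eq:step} and~\eqref{eq:apriori},
\[
 |E_j-E_\Lambda|\le C+C\sum_{i<j}\eta_i\rho_i\le C\eta_j\rho_j .
\]
Together this gives
\[
 \|D^{-\sigma}\Xi D^{-\sigma}\|\le C\eta_j\sum_{i\le j}\rho_i^{1-2\sigma}+C\rho_j^{1/2-2\sigma}\le C\eta_j\rho_j^{1-2\sigma}.
\]
On the other hand, $\|D^\sigma(R_\Lambda-F_{\kappa_j})D^\sigma\|\le C\eta_j\rho_j^{2\sigma-1}$ by~\eqref{eq:apriori}. So for large $j$ the series $\sum_nR_\Lambda(-\Xi R_\Lambda)^n$ converges, and its difference from $F_{\kappa_j}$ obeys the same bound. As in Lemma~\ref{lem:traj}, its sum is $U_j^*(H_\Lambda(P)-E_\Lambda+\zeta)^{-1}U_j$. Letting $\Lambda\to\infty$, we obtain~\eqref{eq:free} with $\mathcal R(\zeta,P)$ in place of $(H(P)+\zeta)^{-1}$.

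\emph{The limit is a resolvent.} On $\F$ put
\begin{equation}\label{eq:G}
 G_j=\big(\kappa_j|P_f|^\gamma+H_f\big)/\rho_j,\qquad\text{so that}\quad G_{j+1}\le(2/Q)\,G_j .
\end{equation}
Proposition~\ref{prop:rules}(v), applied fibrewise, and~\eqref{eq:step} give
\[
 \|(1+G_j)^\sigma(u_j-1)(1+G_j)^{-\sigma}\|\le C\eta_j .
\]
For a unit vector $\Psi$ in the domain of $G_0$ let $n_j=\|G_j^\sigma V_j\Psi\|$. Since $V_{j+1}=u_jV_j$,
\[
 n_{j+1}\le\tfrac14\big(n_j+C\eta_j(1+n_j)\big),
\]
so $n_j\to0$. As also $\kappa_j/\rho_j\to0$, it follows that $(\rho_jF_{\kappa_j}(\rho_j,P)-1)V_j\Psi\to0$ for each $P$. By~\eqref{eq:free}, $\rho_j\mathcal R(\rho_j,P)\to1$ strongly. The kernel of a pseudo-resolvent does not depend on $\zeta$, so $\mathcal R(\zeta,P)$ is injective. It is therefore the resolvent of a self-adjoint operator $H(P)\ge0$. This proves (ii) and (iv).

Finally, for each $j$ the operator $X$ above is now injective, and hence so is $R$. Restricting $R$ to the vacuum of $\F^<$ shows that the limit of $F_{\kappa_j}+W_j$ is the resolvent of a self-adjoint operator. We add $\lim(E_j-E_\Lambda)$ to this operator and call the result $h_j(P)$. The formula for $X$ is then the second claim of (iii).
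\end{proof}

\begin{rem}
By (iii), the Weyl operators with test functions of compact support converge to a regular representation of the canonical commutation relations. In this representation the modes below any given energy couple to the particle exactly as in~\eqref{eq:H}. In particular, the charge $g$ is not renormalised.
\end{rem}

\begin{rem}
On $L^2(\R^d,\F)$ the position of the particle is $x=i\nabla_P$. It commutes with $U_\Lambda$, because $U_\Lambda$ does not depend on $P$. The convergence in (ii) is uniform in $P$, so it holds for the full Hamiltonians, also after adding a bounded potential $V(x)$.
\end{rem}

\begin{rem}
In (R) the coefficient $\kappa$ is the limiting speed of the bare particle. The model has no Lorentz symmetry that would tie it to the speed of the bosons, and our renormalisation does not keep the two equal. It is the parameter held fixed in~\cite{Gr73,DP}, so there is no conflict with those results. We make no claim for small $\kappa_*$, which corresponds to strong renormalised coupling.
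\end{rem}

\section{Applications}\label{sect:appl}

We now show that the particle in the limiting model moves, and describe its boson cloud. We use the following standard facts about the model with cutoff~\cite{Gr72,Fr,Mo}. The number $E_\Lambda$ is an eigenvalue of $H_\Lambda(0)$, with a normalised eigenvector $\psi_\Lambda$. This vector obeys the pull-through formula
\begin{equation}\label{eq:pull}
 a_k\psi_\Lambda=-v_\Lambda(k)\big(H_\Lambda(-k)-E_\Lambda+\omega(k)\big)^{-1}\psi_\Lambda .
\end{equation}
For $g<0$ the semigroups $e^{-tH_\Lambda(P)}$ preserve non-negative wave functions, and $\psi_\Lambda$ may be chosen non-negative. The sign of $g$ is changed by conjugation with $\Gamma(-1)$.

\subsection{The mass shell}

If $\rho_0=1$, the renormalisation condition~\eqref{eq:rencond} refers to the full Hamiltonian, and $\kappa_*$ has a direct meaning.

\begin{prop}
Assume $8\kappa_*m\le1$, which always holds in \textup{(N)}. For $\kappa_*\Omega(P)\le1/2$, the bottom of the spectrum of $H(P)$ is a simple isolated eigenvalue
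\[
 e(P)=\kappa_*\Omega(P)\big(1+O(\kappa_*^{-3/8})\big),
\]
where the constant depends only on $g$. In \textup{(N)}, $e(P)=\kappa_*P^2+o(P^2)$ as $P\to0$.
\end{prop}

\begin{proof}
Here $\F_0=\F$ and $E_\Lambda=E_0$, so $(H(P)+1)^{-1}=(F_{\kappa_0}+W_0)(1,P)$. The free resolvent is at most $1/2$ on $\vac^\perp$ and at least $3/5$ on $\vac$. The perturbation has norm $O(\eta_0)$, so the largest eigenvalue is simple and isolated. By~\eqref{eq:norm} and Taylor's theorem,
\[
 |\langle\vac,W_0(1,P)\vac\rangle|+\|W_0(1,P)\vac\|^2\le C\eta_0\,P^2/r_0^2\le C\eta_0\,\kappa_*\Omega(P).
\]
In (R) the last step uses $P^2=\Omega(\Omega+2m)\le\Omega/\kappa_*$. The shift of the eigenvalue is bounded by a constant times the left hand side. With~\eqref{eq:hk} this proves the first claim. The second follows as in Lemma~\ref{lem:traj}, since~\eqref{eq:rencond} persists in the limit.
\end{proof}

\subsection{Large momentum}

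The remaining results hold for every $m$. For large $|k|$ put
\[
 \zeta_k=\sqrt{b\log|k|}\;\Omega(k).
\]
Part (ii) of the next proposition implies that $H(k)/\zeta_k\to1$ in the strong resolvent sense. In this sense $\zeta_k$ is the kinetic energy of a fast particle.

\begin{prop}\label{prop:high}
Let $\mathcal R_0=(H(0)+1)^{-1}$. As $|k|\to\infty$,
\begin{enumerate}[(i)]
 \item $\inf\spec H(k)\to\infty$;
 \item $\epsilon(k):=\big\|\big(\zeta_k(H(k)+\zeta_k)^{-1}-\tfrac12\big)\mathcal R_0\big\|\to0$;
 \item $\big\|\mathcal R_0\big(\zeta_k(H(k)+\omega(k))^{-1}-1\big)\mathcal R_0\big\|\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $H_f\ge|P_f|$, we have $\|F_{\kappa_j}(\rho_j,k)\|\to0$ for fixed $j$. By~\eqref{eq:free}, $\limsup_k\|(H(k)+\rho_j)^{-1}\|\le C\eta_j/\rho_j$. Letting $j\to\infty$ proves (i).

Now choose $j$ with $k\in S_j$. Then $\zeta_k/(\kappa_j\Omega(k))\to1$ and $\zeta_k\le C\kappa_j\rho_j$. Let $\chi=1_{G_j\le2}$, with $G_j$ from~\eqref{eq:G}. On the range of $\chi$ we have $|P_f|=o(|k|)$ and $H_f=o(\zeta_k)$. Hence, uniformly on this range,
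\begin{equation}\label{eq:onchi}
 \zeta_kF_{\kappa_j}(\zeta_k,k)\to\tfrac12,\qquad \zeta_kF_{\kappa_j}(\omega(k),k)\to1 .
\end{equation}
Let $\|(H(0)+1)\Psi\|\le1$. Inserting~\eqref{eq:free} into $\Psi=(H(0)+\rho_j)^{-1}(H(0)+\rho_j)\Psi$, we get
\[
 \big\|(1+G_j)^\sigma\big(1-\rho_jF_{\kappa_j}(\rho_j,0)\big)V_j\Psi\big\|\le C\eta_j+C/\rho_j\le C\eta_j .
\]
On the range of $1-\chi$ we have $\rho_jF_{\kappa_j}(\rho_j,0)\le1/2$, and so
\begin{equation}\label{eq:offchi}
 \|(1+G_j)^\sigma(1-\chi)V_j\Psi\|\le C\eta_j .
\end{equation}
By~\eqref{eq:free}, replacing $V_j(H(k)+\zeta_k)^{-1}V_j^*$ by the free resolvent causes an error of at most $C\eta_j\kappa_j^{1/8}$ in (ii). This tends to zero, so (ii) follows from~\eqref{eq:onchi} and~\eqref{eq:offchi}.

For (iii),~\eqref{eq:peetre} gives $D(\omega(k),k)^{-\sigma}\le C(\kappa_j\rho_j)^{-\sigma}(1+G_j)^\sigma$, and $(1+G_j)^\sigma V_j\mathcal R_0$ is uniformly bounded by~\eqref{eq:offchi}. So the error from~\eqref{eq:free} is again at most $C\eta_j\kappa_j^{1/8}$. Since $F_{\kappa_j}\le8\rho_j^{2\sigma-1}D^{-2\sigma}$, the free resolvent on the range of $1-\chi$ contributes at most $C\eta_j^2\kappa_j^{1/8}$. The claim now follows from~\eqref{eq:onchi}.
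\end{proof}

\subsection{A logarithmic interior-boundary condition}

In a subcritical model, the interior-boundary condition says that $a_k\psi$ behaves like $-v(k)(\kappa\Omega(k)+\omega(k))^{-1}\psi$ for large $k$, see~\cite{La23}. For the critical ground state it holds in a weak form, with $\zeta_k$ as the denominator. The resulting tail is still not square integrable, so the dressing $U_\Lambda$ cannot converge to a unitary.

\begin{thm}\label{thm:ibc}
In the situation of Theorem~\ref{thm:main} the following hold.
\begin{enumerate}[(i)]
 \item For every $\Phi$ in the domain of $H(0)$,
 \[
  \lim_{|k|\to\infty}\ \limsup_{\Lambda\to\infty}\Big|\Big\langle U_\Lambda\Phi,\ \frac{\zeta_k}{v(k)}\,a_k\psi_\Lambda+\psi_\Lambda\Big\rangle\Big|=0 .
 \]
 \item Let $\Pi_{K,K'}$ be the projection to the vectors without bosons in $\{K\le|k|\le K'\}$. Then for every $K$
 \[
  \lim_{K'\to\infty}\ \limsup_{\Lambda\to\infty}\|\Pi_{K,K'}\psi_\Lambda\|^2=0 .
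 \]
 In particular, $\psi_\Lambda$ converges weakly to zero in $\F$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}(ii), $(1-\mathcal R_0)U_\Lambda^*\psi_\Lambda\to0$. Thus (i) follows from~\eqref{eq:pull} and Proposition~\ref{prop:high}(iii).

For (ii) we may assume that $g<0$, and that $K$ is so large that $\zeta_k\ge\omega(k)$ for $|k|\ge K$. The limit in $K'$ exists by monotonicity; call it $p$. Write $\Pi=\Pi_{K,K'}$. For $f$ supported in $\{K\le|k|\le K'\}$ we have $\|a^*(f)\Pi\psi_\Lambda\|\le\|f\|$, and therefore
\[
 \int_{K\le|k|\le K'}|\langle\Pi\psi_\Lambda,a_k\psi_\Lambda\rangle|^2\,dk\le1 .
\]
Both $\psi_\Lambda$ and $\Pi\psi_\Lambda$ are non-negative. By positivity of the semigroup, the matrix element decreases if $\omega(k)$ is replaced by $\zeta_k$ in~\eqref{eq:pull}. Hence, as $\Lambda\to\infty$,
\[
 \langle\Pi\psi_\Lambda,a_k\psi_\Lambda\rangle\ge\frac{|v(k)|}{\zeta_k}\Big(\tfrac12\|\Pi\psi_\Lambda\|^2-\epsilon(-k)-o(1)\Big).
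\]
Apply Fatou's lemma along a sequence of cutoffs that realises the upper limit, and then let $K'\to\infty$. This gives
\[
 \int_{|k|\ge K}\frac{v(k)^2}{\zeta_k^2}\Big(\frac p2-\epsilon(-k)\Big)_+^2dk\le1 .
\]
The function $v(k)^2/\zeta_k^2$ is comparable to $|k|^{-d}/\log|k|$, which is not integrable. Since $\epsilon(-k)\to0$, we must have $p=0$. Weak convergence follows because every vector without bosons in $\{|k|\ge K\}$ lies in the range of $\Pi_{K,K'}$, and the union of these vectors over $K$ is dense.
\end{proof}

\appendix

\section{Perturbation Theory to Fourth Order}\label{app}

Here we estimate the coefficients used in Lemma~\ref{lem:beta}. Let $f$ be the restriction of $v_\Lambda$ to at most $w$ consecutive shells, starting with $S_j$. Assume that $j\ge1$, $\kappa\ge\kappa_{\min}$ and $\kappa m\le\rho_j$. Then $\Omega(k)$, $\omega(k)$ and $|k|^\gamma$ are comparable on the support of $f$, and $f(k)^2|k|^{-2\gamma}\le C|k|^{-d}$. The lowest eigenvalue of $\kappa\Omega_y+H_f+\phi(f)$ is analytic in $(g,y)$ near $(0,0)$. We denote its term of order $n$ in $g$ by $e^{(n)}(y)$.

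\begin{lem}\label{lem:pert}
We have
\[
 \partial_*e^{(2)}(0)=-\frac1\kappa\int\frac{f^2}{\Omega^2}\,dk+O(w\kappa^{-2}),\qquad \partial_*e^{(4)}(0)=O(w^2\kappa^{-3/2}).
\]
\end{lem}

\begin{proof}
In (N) write $z=P^2$. The excitation energies for one and two bosons are
\[
 A_k=\kappa(\Omega(P-k)-z)+\omega(k),\qquad A_{kl}=\kappa(\Omega(P-k-l)-z)+\omega(k)+\omega(l).
\]
We have $e^{(2)}=-\int f^2/A_k$. At $y=0$ this gives $\partial_*e^{(2)}=-\int\kappa f^2/A_k^2$ in (R), and $\partial_*e^{(2)}=-\int4\kappa^2k_1^2f^2/A_k^3$ in (N). The angular average of $4k_1^2$ in $\R^4$ is $k^2$, so the first claim follows.

With $c=A_{kl}-A_k-A_l$, the fourth order term is
\begin{align*}
 e^{(4)}&=\iint f(k)^2f(l)^2\Big[\frac1{A_k^2A_l}-\frac1{2A_{kl}}\Big(\frac1{A_k}+\frac1{A_l}\Big)^2\Big]dk\,dl\\
 &=\frac12\iint f(k)^2f(l)^2\,\frac{(A_k+A_l)\,c}{A_k^2A_l^2A_{kl}}\,dk\,dl .
\end{align*}
By symmetry we may assume $|l|\le|k|$ in pointwise bounds. At $y=0$, $A_k$ is comparable to $\kappa|k|^\gamma$, and $A_{kl}\ge\kappa|k+l|^\gamma+|k|^\gamma$.

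In (R) we have $|c|\le2\kappa|l|$ at $y=0$, and the $z$-derivatives of $A_k$, $A_l$, $A_{kl}$ and $c$ are $\pm\kappa$. So $\partial_*$ of the last fraction is bounded by
\begin{equation}\label{eq:twoloop}
 \frac{C}{\kappa^2|k|^\gamma|l|^\gamma}\Big(\frac1{|l|^\gamma A_{kl}}+\frac\kappa{A_{kl}^2}\Big).
\end{equation}
In (N) we have $c=2\kappa\,k\cdot l$, and $A_k+A_l=A_{kl}-c$ gives
\[
 e^{(4)}=\kappa\Big|\int\frac{k\,f(k)^2}{A_k^2}\,dk\Big|^2-\iint f(k)^2f(l)^2\,\frac{2\kappa^2(k\cdot l)^2}{A_k^2A_l^2A_{kl}}\,dk\,dl .
\]
The first integral vanishes at $P=0$ and its derivative is $O(w\kappa^{-2})$. It therefore contributes $O(w^2\kappa^{-3})$. In the second integral the denominators are affine in $P$. At $P=0$ the logarithmic derivatives of $A_k$ and $A_l$ are at most $2/|l|$, and that of $A_{kl}$ is at most $2(\kappa/A_{kl})^{1/2}$. So $\partial_*$ of this fraction is again bounded by~\eqref{eq:twoloop}.

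In both models $A_{kl}\ge|k|^\gamma$ and $A_{kl}^2\ge\sqrt\kappa\,|k|^{2\gamma-1}|k+l|$. Hence the product of~\eqref{eq:twoloop} with $f(k)^2f(l)^2$ is at most
\[
 C\kappa^{-3/2}|k|^{-d}|l|^{-d}\big(1+|l|/|k+l|\big).
\]
Its integral over $|l|\le|k|$, with $k$ and $l$ in the support of $f$, is $O(w^2\kappa^{-3/2})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFS} V.~Bach, J.~Fr\"ohlich, I.~M.~Sigal, \emph{Renormalization group analysis of spectral problems in quantum field theory}, Adv. Math. \textbf{137} (1998).

\bibitem{BL} T.~Binz, J.~Lampart, \emph{An abstract framework for interior-boundary conditions}, arXiv preprint (2021).

\bibitem{DP} D.-A.~Deckert, A.~Pizzo, \emph{Ultraviolet properties of the spinless, one-particle Yukawa model}, Commun. Math. Phys. \textbf{327} (2014), arXiv:1208.2646.

\bibitem{FHV} M.~Falconi, B.~Hinrichs, J.~Valent\'in Mart\'in, \emph{Wave function renormalization for particle-field interactions}, arXiv:2603.07045.

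\bibitem{FMRS} J.~Feldman, J.~Magnen, V.~Rivasseau, R.~S\'en\'eor, \emph{A renormalizable field theory: the massive Gross--Neveu model in two dimensions}, Commun. Math. Phys. \textbf{103} (1986).

\bibitem{Fr} J.~Fr\"ohlich, \emph{Existence of dressed one electron states in a class of persistent models}, Fortschr. Phys. \textbf{22} (1974).

\bibitem{Fu} S.~Futakuchi, \emph{The effective mass of the Pauli--Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization}, arXiv:2610.34125.

\bibitem{GK} K.~Gaw\k{e}dzki, A.~Kupiainen, \emph{Gross--Neveu model through convergent perturbation expansions}, Commun. Math. Phys. \textbf{102} (1985).

\bibitem{Gr72} L.~Gross, \emph{Existence and uniqueness of physical ground states}, J. Funct. Anal. \textbf{10} (1972).

\bibitem{Gr73} L.~Gross, \emph{The relativistic polaron without cutoffs}, Commun. Math. Phys. \textbf{31} (1973).

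\bibitem{HS} F.~Hiroshima, H.~Spohn, \emph{Mass renormalization in nonrelativistic quantum electrodynamics}, J. Math. Phys. \textbf{46} (2005), arXiv:math-ph/0310043.

\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{La19} J.~Lampart, \emph{A nonrelativistic quantum field theory with point interactions in three dimensions}, Ann. Henri Poincar\'e \textbf{20} (2019).

\bibitem{La23} J.~Lampart, \emph{Hamiltonians for polaron models with subcritical ultraviolet singularities}, Ann. Henri Poincar\'e \textbf{24} (2023), arXiv:2203.07253.

\bibitem{LS} J.~Lampart, J.~Schmidt, \emph{On Nelson-type Hamiltonians and abstract boundary conditions}, Commun. Math. Phys. \textbf{367} (2019).

\bibitem{LSTT} J.~Lampart, J.~Schmidt, S.~Teufel, R.~Tumulka, \emph{Particle creation at a point source by means of interior-boundary conditions}, Math. Phys. Anal. Geom. \textbf{21} (2018).

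\bibitem{Mo} J.~S.~M{\o}ller, \emph{The translation invariant massive Nelson model: I. The bottom of the spectrum}, Ann. Henri Poincar\'e \textbf{6} (2005).

\bibitem{Ne} E.~Nelson, \emph{Interaction of nonrelativistic particles with a quantized scalar field}, J. Math. Phys. \textbf{5} (1964).

\bibitem{Pi} A.~Pizzo, \emph{One-particle (improper) states in Nelson's massless model}, Ann. Henri Poincar\'e \textbf{4} (2003).

\bibitem{Sl} A.~D.~Sloan, \emph{The polaron without cutoffs in two space dimensions}, J. Math. Phys. \textbf{15} (1974).

\bibitem{TT} S.~Teufel, R.~Tumulka, \emph{Hamiltonians without ultraviolet divergence for quantum field theories}, Quantum Stud. Math. Found. \textbf{8} (2021).

\bibitem{Wi} K.~G.~Wilson, \emph{Model of coupling-constant renormalization}, Phys. Rev. D \textbf{2} (1970).

\end{thebibliography}

\end{document}
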